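\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[A characterization of the tacnode and Pearcey processes]
{Non-colliding Brownian motions and a characterization of the tacnode and Pearcey processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider doubly infinite systems of non-colliding curves with the Brownian Gibbs property. We assume a mild growth condition and that only one of the gaps between the curves opens at large times. If this gap opens superlinearly in both time directions, we show that the system is a tacnode process. If it opens superlinearly in one direction and stays sublinear in the other, the system is a Pearcey process. In both cases the finitely many parameters may be random. No determinantal structure, stationarity or limit shape is assumed. We also show that, between any two times, a system satisfying the growth condition is the limit of finitely many non-colliding Brownian bridges.
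\end{abstract}

\maketitle

\section{Introduction and results}\label{sect1}
\subsection{Introduction}\label{sect1.1}
A large number of Brownian motions conditioned not to collide fill out a region in space-time, and the local picture near a point is governed by the geometry of the region. One finds the sine process in the interior, the Airy process at a smooth boundary point \cite{PS02}, the Pearcey process at a cusp \cite{BH98}, \cite{TW06}, and the tacnode process where two groups of paths touch. The tacnode kernel was computed in \cite{AFvM13}, \cite{DKZ11} and \cite{Jo13}, and in asymmetric form in \cite{FV12}. The different formulas were reconciled in \cite{AJvM14} and \cite{De18}. In \cite{Jo13} the tacnode is pictured as a collision of two Airy processes, and it is predicted to be a universal limit.

These processes are defined by kernels that come out of solvable models. To understand why they should be universal one wants a description that involves no formula. Any limit of a model whose paths avoid each other and are locally Brownian is expected to have the Brownian Gibbs property of Corwin and Hammond \cite{CH14}. The question is therefore whether this property, together with the rough geometry of the paths, determines the process. For the Airy process the answer is yes. Aggarwal and Huang \cite{AH23} proved that a Gibbs ensemble whose top curve is asymptotically a parabola is the Airy line ensemble up to an affine shift, see also \cite{DM21}. Their theorem has been used to prove limit theorems in models that are not determinantal, \cite{ACH24}. At a single time the sine and Airy processes are also characterized by loop equations, \cite{BoH26}. We know of no such result for the Pearcey or the tacnode process, and universality theorems like \cite{HYZ24} proceed by comparison with a solvable model. One difficulty is that these processes have no top curve. There are infinitely many curves on both sides, and either side could transmit an influence from infinity.

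In this paper we characterize both processes. We show that they are the only doubly infinite Gibbs ensembles of moderate growth in which a single gap opens superlinearly, the tacnode process if it opens in both time directions and the Pearcey process if it opens in one. The rates $t^2$ and $|t|^{3/2}$ at which the gap opens are not assumed. They are part of the conclusion.

The proof has three steps. First we show that distant curves have no influence over a bounded time interval. This rests on a concavity property of non-colliding bridges as functions of their boundary data. Next we show that curves which are asymptotically parallel in the future evolve as a Dyson Brownian motion. Finally we determine the limits of Dyson Brownian motions started in the distant past. The necessary compactness is obtained by inserting one more curve in the opening gap and following its mean.

We use the monotone couplings of \cite{CH14}, a version of the gap monotonicity of \cite{AH23}, and the log-concavity of non-colliding bridges, which was exploited in \cite{Wu24}. The reason that only cubic and quartic exponents survive in the last step is the same as in Newman's theorem on Fourier transforms with real zeros, \cite{Ne76}, although we do not use that theorem.

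\subsection{Results}\label{sect1.2}
A {\it line ensemble} indexed by an interval $J\subseteq\Z$ is a family $X=(x_j)_{j\in J}$ of random continuous functions of time whose {\it gaps}
\[
g_j(t)=x_{j+1}(t)-x_j(t)
\]
are positive. It is a {\it Gibbs ensemble} if the following holds for all $k\le l$ in $J$ and all $s<u$. Given the values $x_j(t)$ with $(j,t)\notin[k,l]\times(s,u)$, the curves $x_k,\dots,x_l$ on $[s,u]$ are independent standard Brownian bridges conditioned not to meet each other, $x_{k-1}$ or $x_{l+1}$. A missing neighbour is taken to be $\mp\infty$. Convergence in law will refer to locally uniform convergence of each curve. The Gibbs property is preserved by the maps
\begin{equation}\label{sym}
x_j(t)\mapsto\lambda^{-1}x_j(\lambda^2t+t_0)+vt+x_*,\qquad\lambda>0.
\end{equation}

Let $X$ be indexed by $\Z$ and defined for all $t\in\R$. We call $X$ {\it tame} if almost surely, for every $T$,
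\begin{equation}\label{tame}
\frac{|x_j(0)|}{\sqrt{|j|}}\to\infty,\qquad
\max_{|t|\le T}\frac{|x_j(t)-x_j(0)|}{|x_j(0)|}\to0
\end{equation}
as $|j|\to\infty$. We say that $X$ {\it opens} at $+\infty$, or at $-\infty$, if almost surely
\begin{equation}\label{open}
\frac{x_1(t)}{|t|}\to\infty,\qquad\frac{x_0(t)}{|t|}\to-\infty
\end{equation}
as $t\to+\infty$, or $t\to-\infty$. The {\it tail $\sigma$-algebra} of $X$ is
\[
\mathcal T=\bigcap_{n\ge1}\sigma\big(x_j(t)\,;\,|j|>n\text{ or }|t|\ge n\big).
\]

Before stating the results we define the limiting processes. Let $p_\tau(x,y)=(2\pi\tau)^{-1/2}e^{-(x-y)^2/2\tau}$ if $\tau>0$, and $p_\tau=0$ otherwise. For a real polynomial $V$ of degree $3$ or $4$ with negative leading coefficient, set
\begin{equation}\label{KV}
K_V(s,x;t,y)=-p_{s-t}(x,y)+\frac1{(2\pi i)^2}\int_\Gamma dw\int_\gamma dz\,
\frac{e^{V(w)-tw^2/2-yw}}{e^{V(z)-sz^2/2-xz}}\frac1{w-z}.
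\end{equation}
Here $\Gamma$ is a vertical line, oriented upwards, with $V''(\re w)>t$ if $V$ is cubic. Let $\gamma_+$ go from $\infty e^{\pi i/4}$ to $\infty e^{-\pi i/4}$ to the right of $\Gamma$, and $\gamma_-$ from $\infty e^{-3\pi i/4}$ to $\infty e^{3\pi i/4}$ to the left of $\Gamma$. We take $\gamma=\gamma_+$ if $V$ is cubic and $\gamma=\gamma_+\cup\gamma_-$ if $V$ is quartic. Two polynomials of the same degree give determinantal processes that are related by a map (\ref{sym}).

For $V(w)=-w^4/4$, (\ref{KV}) is the {\it extended Pearcey kernel} of \cite{TW06}, with time reversed. For cubic $V$ it is, up to a change of variables and a conjugation, the extended Airy kernel. It then describes a Gibbs ensemble indexed by $j\ge1$, the parabolic Airy line ensemble of \cite{CH14} turned upside down. We call this an {\it upper Airy ensemble}, and its mirror image, indexed by $j\le0$, a {\it lower Airy ensemble}.

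Take independent upper and lower Airy ensembles with arbitrary parameters, and set
\begin{equation}\label{m}
m=\min_{t\in\R}\,(x_1(t)-x_0(t)).
\end{equation}
By the metric composition law for the directed landscape, \cite{DOV22}, $-m$ is an increasing affine function of a GUE Tracy--Widom variable. Hence $m$ has no atoms, $\Prob(m>a)>0$ for every $a$, and $\log\Prob(m>a)\sim-ca^3$ as $a\to\infty$, \cite{RRV11}. The pair conditioned on $m>0$ will be called a {\it tacnode ensemble}. The name is justified by the following proposition.

\begin{proposition}\label{propkernel}
After a map (\ref{sym}) and a linear change of the time unit, a tacnode ensemble is the determinantal process given by the extended tacnode kernel of \cite{FV12}. If the two Airy ensembles have the same curvature, this is the extended tacnode process of \cite{Jo13}.
\end{proposition}

Our main result is

\begin{theorem}\label{thmmain}
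Let $X$ be a tame Gibbs ensemble indexed by $\Z$ that opens at $-\infty$. Assume that $g_j(t)/t\to0$ almost surely as $t\to+\infty$, for every $j\ne0$.
\begin{itemize}
\item[(a)] If $X$ opens at $+\infty$, then conditionally on $\mathcal T$ it is a tacnode ensemble.
\item[(b)] If also $g_0(t)/t\to0$ almost surely as $t\to+\infty$, then conditionally on $\mathcal T$ the points $(t,x_j(t))$ form a determinantal process with kernel $K_V$ for a quartic $V$, that is, a Pearcey process.
\end{itemize}
\end{theorem}

Thus $X$ is a mixture over six parameters in case (a) and over four in case (b). Mixtures cannot be avoided, since a random translation preserves the assumptions. The theorem and the proposition are proved in section \ref{sect5}. The first step needs no assumption on the behaviour at large times, and is our second result.

\begin{theorem}\label{thmstrip}
Let $X$ be a tame Gibbs ensemble indexed by $\Z$, and let $s<u$. Consider the Brownian bridges from $x_j(s)$ at time $s$ to $x_j(u)$ at time $u$, $k\le j\le l$, conditioned only not to meet each other. Almost surely, as $k\to-\infty$ and $l\to\infty$, their law converges to the conditional law of $X$ on $[s,u]$ given all curves at all times outside $(s,u)$.
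\end{theorem}

This will be proved in section \ref{sect3}.

\begin{remark}\label{rem1}
Tacnode ensembles satisfy the assumptions in (a). Indeed, the curves of an Airy ensemble become stationary when one fixed parabola is subtracted, and $x_j(0)$ is of order $j^{2/3}$. The assumptions then follow from (\ref{subg}) below, and they survive the conditioning. For the Pearcey process we prove only the uniqueness statement (b). Its assumptions reflect the density of that process, with edges of order $|t|^{3/2}$ and $x_j(0)$ of order $|j|^{3/4}$, but we do not verify them here.

We do not treat ensembles with wanderers, \cite{CDDF26}, ensembles in which different gaps open in the two directions, as in \cite{BuL19}, or ensembles in which no gap opens. We do not know if (\ref{tame}) can be removed.
\end{remark}

\section{Finite systems}\label{sect2}

The three lemmas in this section are proved in section \ref{sect6}.

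\subsection{Comparison}\label{sect2.1}
For a finite interval $J$ and ordered configurations $x,y$, let $B^J(x,y)$ denote the Brownian bridges from $x$ at time $s$ to $y$ at time $u$, conditioned not to collide. We may also condition them to stay above a continuous {\it floor} $f$ and below a continuous {\it ceiling} $h$, but there is no floor or ceiling unless one is mentioned. In that case coinciding endpoints are allowed, by continuity.

The {\it Dyson system} $D^J(x,c)$ is the process started from $x$ at time $s$ whose law on $[s,t]$ has the density
\[
1_{\text{no collision}}\,\Delta(x(t))/\Delta(x)
\]
with respect to independent Brownian motions with drift $c$, where $\Delta$ is the Vandermonde determinant. It solves
\begin{equation}\label{DBM}
dx_j=dW_j+\Big(c+\sum_{i\ne j}\frac1{x_j-x_i}\Big)dt.
\end{equation}
By the Karlin--McGregor formula, it is the limit of $B^J(x,y)$ as $u\to\infty$ whenever $y_j/u\to c$ for all $j$. By a {\it free system} we mean $B^J(x,y)$ or $D^J(x,c)$. Domination will always mean stochastic domination, jointly over all indices and times.

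\begin{lemma}\label{lemcomp}
\begin{itemize}
\item[(a)] The curves of $B^J(x,y)$, with floor $f$ and ceiling $h$, are stochastically increasing in $x,y,f$ and $h$.
\item[(b)] Let the gaps of $x',y'$ be at least those of $x,y$. Then the gaps of $B^J(x',y')$ dominate those of $B^J(x,y)$ with any floor and ceiling.
\item[(c)] Suppose that there is no floor. Then the expected sum of the $i$ lowest curves at a given time is a concave function of $(x,y,h)$.
\end{itemize}
\end{lemma}

The outer curves of a system act as floor and ceiling for the inner ones. Hence (b) shows that the gaps of a free system decrease when $J$ is enlarged.

\subsection{Mean curves}\label{sect2.2}
We write $\bar x_j(t)=\E x_j(t)$, $\bar g_j(t)=\E g_j(t)$ and $\tilde x_j=x_j-\bar x_j$. For a free system we define the {\it pressure} in the gap $g_j$ as the second derivative, in the sense of distributions,
\[
\Pi_j=\Big(\sum_{i\le j}\bar x_i\Big)''.
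\]
Thus $\bar x_j''=\Pi_j-\Pi_{j-1}$, where the pressure vanishes below the lowest and above the highest curve.

\begin{lemma}\label{lemmean}
Consider a free system. In (\ref{cone}) and (\ref{press2}) we assume that its time interval contains $0$.
\begin{itemize}
\item[(a)] Its finite-dimensional distributions are log-concave, and
\begin{equation}\label{subg}
\E e^{\theta(\tilde x_j(t)-\tilde x_j(t'))}\le e^{\theta^2|t-t'|/2},\qquad\theta\in\R.
\end{equation}
For each $\epsilon>0$ there is a constant $C(\epsilon)$, independent of the system, such that
\begin{equation}\label{cone}
\Prob\big(|\tilde x_j(t)-\tilde x_j(0)|\le C(\epsilon)+\epsilon|t|\text{ for all }t\big)\ge1-\epsilon.
\end{equation}
\item[(b)] $\Pi_j$ is a positive measure, which increases if $g_j$ decreases stochastically. For continuous $\phi\ge0$,
\begin{equation}\label{press1}
\int\phi\,d\Pi_j\le-\log\Prob(g_j(t)>\phi(t)\text{ for all }t).
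\end{equation}
\item[(c)] There is an absolute constant $C_0$ such that
\begin{equation}\label{press2}
\int\big(\bar g_j(t)-C_0-|t|\big)_+\,d\Pi_j(t)\le C_0.
\end{equation}
\end{itemize}
\end{lemma}

If log-concave random variables converge in law, then so do their moments. Hence convergence in law of free systems implies pointwise convergence of their mean curves, and (a) is inherited by all limits of free systems.

\subsection{Limits}\label{sect2.3}
We call a sequence of systems on a time interval $I$ {\it non-degenerate} if, for every $j$ and every compact $I'\subseteq I$,
\begin{equation}\label{nondeg}
\lim_{\epsilon\to0}\liminf_{n\to\infty}\Prob\big(\min_{I'}g_j>\epsilon\big)=1.
\end{equation}

\begin{lemma}\label{lemlimit}
Let $X^n$ be a non-degenerate sequence of free systems, indexed by intervals $J_n\uparrow J$ and started at time $s$ from restrictions of one configuration. Assume that one of the following holds.
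\begin{itemize}
\item[(i)] They are bridges on $I=[s,u]$ that end at restrictions of one configuration.
\item[(ii)] Their time intervals increase to $I=[s,\infty)$, and each $\bar g_j(s+1)$ is bounded in $n$.
\end{itemize}
Then $X^n-\ell_n$ is tight for some non-random linear functions $\ell_n$ vanishing at $s$, with $\ell_n=0$ in case (i). Every limit is a Gibbs ensemble on $I$, and the mean curves converge locally uniformly along a convergent subsequence. If two such limits have the same boundary configurations and their gaps have the same joint law, then they have the same law, in case (ii) up to the addition of a non-random linear function.
\end{lemma}

\section{The ensemble between two times}\label{sect3}

In this section we prove theorem \ref{thmstrip}. We may take $[s,u]=[0,T]$. Let $Q$ be the conditional law in the theorem, and write $x=x(0)$, $y=x(T)$. For almost every value of the conditioning, $Q$ is a Gibbs ensemble on $[0,T]$, and (\ref{tame}) holds $Q$-almost surely.

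By lemma \ref{lemcomp}(b), the gaps of $B^J(x,y)$ decrease as $J$ grows, and they dominate those of $Q$. If $J$ increases to an infinite interval $J_\infty$, the sequence is therefore non-degenerate and the law of its gaps converges. By lemma \ref{lemlimit}, $B^J(x,y)$ converges to a limit $B^{J_\infty}$ which does not depend on how $J_\infty$ is exhausted. In particular $B^{[k,\infty)}\to B^{\Z}$ as $k\to-\infty$. We will show that
\begin{equation}\label{dom}
\text{the curves $x_j$, $j\ge k$, under $Q$ dominate $B^{[k,\infty)}$.}
\end{equation}
Then $Q$ dominates $B^\Z$. The same argument for the mirror image of $X$ shows that $B^\Z$ dominates $Q$, and the theorem follows.

To simplify the notation let $k=1$. Let $Z_l(h)$ be $B^{[1,l]}(x,y)$ with the ceiling $h$ and no floor. By the Gibbs property and lemma \ref{lemcomp}(a), given the other curves, $x_1,\dots,x_l$ dominate $Z_l(x_{l+1})$. This system is in turn dominated by $Z_l(\infty)=B^{[1,l]}(x,y)$. Fix $i$ and $t$, and let $\Phi_l(x,y,h)$ be the expected sum of the $i$ lowest curves of $Z_l(h)$ at time $t$. It suffices to prove that, $Q$-almost surely,
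\begin{equation}\label{PL}
\liminf_{l\to\infty}\Phi_l(x,y,x_{l+1})\ge\Phi:=\lim_{l\to\infty}\Phi_l(x,y,\infty).
\end{equation}
Indeed, the ordered systems $Z_l(x_{l+1})$ and $Z_l(\infty)$ then have asymptotically equal means. They therefore have the same finite-dimensional limits, and this gives (\ref{dom}).

The idea is to write the true boundary data as at least a convex combination of data with a very high ceiling and data that are much lower. The ensemble $\frac12x_j(4t)$ is also a Gibbs ensemble, with boundary values
\[
x'=\tfrac12x(0),\qquad y'=\tfrac12x(4T)
\]
on $[0,T]$. By the first part of the proof, applied to this ensemble, $\Phi_l(x',y',\infty)$ almost surely has a finite limit $\Phi'$. By (\ref{tame}) there is a $C\ge0$ such that $x'_j-C\le x_j$ and $y'_j-C\le y_j$ for all $j\ge1$.

Let $R=x_{l+1}(0)$ and $0<\delta<1$. Again by (\ref{tame}), for large $l$ and all $t\in[0,T]$,
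\[
x_{l+1}(t)\ge(1-\delta/8)R\ge(1-\delta)(1+\delta/8)R+\delta(3R/4-C).
\]
Parts (a) and (c) of lemma \ref{lemcomp} now give
\begin{equation}\label{conc}
\Phi_l(x,y,x_{l+1})\ge(1-\delta)\,\Phi_l\big(x,y,(1+\delta/8)R\big)+\delta\big(\Phi_l(x',y',3R/4)-iC\big).
\end{equation}
The two constant ceilings on the right are not felt in the limit. The top curve of $B^{[1,l]}(x,y)$ is dominated by $\max(x_l,y_l)$ plus the top curve of $l$ non-colliding bridges from $0$ to $0$. The maximum of the latter is $O(\sqrt l)$ in probability, and $\sqrt l=o(R)$. Hence $B^{[1,l]}(x,y)$ stays below $(1+\delta/8)R$ with probability tending to $1$. In the same way $B^{[1,l]}(x',y')$ stays below $3R/4$. Since the variances are bounded by (\ref{subg}), the right side of (\ref{conc}) tends to $(1-\delta)\Phi+\delta(\Phi'-iC)$. Letting $\delta\to0$ we obtain (\ref{PL}). This completes the proof of theorem \ref{thmstrip}.

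\section{Dyson systems started in the distant past}\label{sect4}

\subsection{Parallel curves}\label{sect4.1}
We first show that bridges whose distant endpoints have sublinear gaps behave as a Dyson system. No uniformity in the index is required.

\begin{proposition}\label{propDyson}
Let $B_n=B^{J_n}(x,y^n)$ be a non-degenerate sequence on $[s,u_n]$, where $u_n\to\infty$ and $J_n\uparrow J$. Assume that $y^n_{j+1}-y^n_j=o(u_n)$ for each fixed gap. Then, along a subsequence, there are drifts $c_n$ and linear functions $\ell_n$ such that $B_n-\ell_n$ and $D^{J_n}(x,c_n)-\ell_n$ converge in law to the same limit. Their mean curves converge locally uniformly on $[s,\infty)$.
\end{proposition}

\begin{proof}
Take $s=0$. For a fixed finite $J'\subset J$, the gaps of $B_n$ are dominated by those of $B^{J'}(x,y^n)$. The latter converge to the gaps of $D^{J'}(x,0)$. Thus lemma \ref{lemlimit} applies, and $B_n-\ell_n\to Y$ along a subsequence, where the gaps of $Y$ are dominated by those of every $D^{J'}(x,0)$.

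Consequently the sequence $D^{J_n}(x,0)$ is also non-degenerate. After subtraction of linear functions it converges along a further subsequence to some $D$. The gaps of $D$ dominate those of $Y$, and are dominated by those of each $D^{J_n}(x,0)$.

Conversely, the gaps of $B_n$ dominate those of the bridges $B^{J_n}(x,0)$, which all end at the same point. These bridges are obtained from $D^{J_n}(x,0)$ by the transformation
\[
x_j(t)\mapsto(1-t/u_n)\,x_j\big(t/(1-t/u_n)\big).
\]
So the gaps of $B_n$ dominate those of $D$ transformed in the same way. Let $n\to\infty$. Since $D$ has continuous paths, the gaps of $Y$ dominate those of $D$, and hence have the same law. By lemma \ref{lemlimit}, $Y$ and $D$ differ by a linear function. All the linear functions vanish at $0$, so they can be absorbed in the drift $c_n$.
\end{proof}

\subsection{Compactness}\label{sect4.2}
We now let the starting time tend to $-\infty$.

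\begin{proposition}\label{proplimit}
Let $D_n$ be Dyson systems started from distinct points at times $-T_n\to-\infty$. Assume one of the following, where the inequalities should hold for every $K$, with $C=C(K)$, for all large $n$.
\begin{itemize}
\item[(P)] The curves $\bar x_0,\bar x_1$ are bounded in $n$ at each time, and $\bar x_1(t)\ge K|t|-C$, $\bar x_0(t)\le C-K|t|$ for $-T_n\le t\le0$.
\item[(A)] The lowest curve is $x_1$, the curve $\bar x_1$ is bounded in $n$ at each time, and $\bar x_1(t)\ge K|t|-C$ for all $t\ge-T_n$.
\end{itemize}
Then, along a subsequence, the correlation kernels converge locally uniformly in the space variables to $K_V$, where $V$ is quartic in case (P) and cubic in case (A). In case (A), $D_n$ converges in law to an upper Airy ensemble.
\end{proposition}

We suppress the index $n$. Let $a_j$ be the starting points and $c$ the drift, and set $b_j=a_j/T$. The assumptions at $t=-T$ show that $b_1\to\infty$ and, in case (P), that $b_0\to-\infty$. Define
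\begin{equation}\label{F}
F(w)=e^{Tw^2/2+cTw}\prod_j\Big(1-\frac w{b_j}\Big),\qquad
\psi(w)=\frac{F'(w)}{F(w)}=Tw+cT+\sum_j\frac1{w-b_j}.
\end{equation}

\begin{lemma}\label{lemF}
Along a subsequence, $F\to e^V$ locally uniformly in $\mathbb C$. The real polynomial $V$ has negative leading coefficient, and has degree $4$ in case (P) and $3$ in case (A).
\end{lemma}

\begin{proof}
Fix $w\in\R$. Consider the Dyson system with the same drift and one more curve $x_*$, started at $Tw$. For large $n$ this point lies below $a_1$, and above $a_0$ in case (P). Denote the other curves of the new system by $x_j'$. If we regard its lowest curve as a floor, or its highest as a ceiling, lemma \ref{lemcomp}(a) gives
\begin{equation}\label{inter}
\bar x_0'\le\bar x_0\le\bar x_*\le\bar x_1\le\bar x_1',
\end{equation}
where the first two inequalities are absent in case (A). Let $\Pi^+$ and $\Pi^-$ be the pressures just above and just below $x_*$, so that $\Pi^-=0$ in case (A). Set $\beta(t)=\bar x_*(t)+wt$. Then $\beta(-T)=0$ and $\beta''=\Pi^+-\Pi^-$. By (\ref{DBM}) the initial slope of $\beta$ is $\psi(w)/T$, and so
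\begin{equation}\label{taylor}
\beta(t)=\Big(1+\frac tT\Big)\psi(w)+\int_{-T}^t(t-r)\,d(\Pi^+-\Pi^-)(r).
\end{equation}

Use the assumptions with $K=|w|+3$. By (\ref{inter}), the mean gaps above and below $x_*$ are at least $3|t|-C-\beta(t)$ and $3|t|-C+\beta(t)$. Hence (\ref{press2}) gives, with $C_1=C+C_0$,
\begin{equation}\label{star}
\int\big(2|t|-C_1\mp\beta(t)\big)_+\,d\Pi^\pm(t)\le C_0.
\end{equation}
The integral is over $[-T,0]$ in case (P) and over $[-T,\infty)$ in case (A). Below, $G$ is the Green function of an interval $(t_1,t_2)$, so that $f(t)=-\int G(t,r)f''(dr)$ if $f$ vanishes at the endpoints. We have $0\le G(t,r)\le\min(G(t,t),t_2-r)$.

We first show that $\beta(0)$ is bounded. By (\ref{inter}) only the lower bound in case (A) needs a proof. Let $H=C_1+2C_0$, and suppose that $\beta(0)<-H$. Let $(t_1,t_2)$ be the maximal interval around $0$ on which $f(t)=\beta(t)-t_++H$ is negative. All curves have asymptotic slope $c$, and $c\ge K$ by (A). So this interval is bounded, and $f$ vanishes at its endpoints. On it the integrand in (\ref{star}) is at least $2C_0$, whence $\Pi^+((t_1,t_2))\le1/2$. Since $f''=\Pi^+-\delta_0$ we get $f(0)\ge G(0,0)/2>0$, a contradiction.

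Next, $\beta$ is bounded on all of $[-T,0]$. Let $H'=\max(C_1,|\beta(0)|)$, and consider a maximal interval $(t_1,t_2)\subset[-T,0]$ on which $\beta>H'$. There
\[
\beta(t)-H'\le\int_{t_1}^{t_2}G(t,r)\,d\Pi^-(r)\le\int_{t_1}^{t_2}|r|\,d\Pi^-(r)\le C_0
\]
by (\ref{star}). In the same way $\beta\ge-H'-C_0$. Now (\ref{star}) shows that
\begin{equation}\label{far}
\int_{-T}^{-M}|r|\,d\Pi^\pm(r)\le C_0
\end{equation}
for some $M$ independent of $n$. Taking $t=-M$ in (\ref{taylor}), we conclude that $\psi(w)$ is bounded in $n$, for each real $w$.

The third difference of $\psi$ at the points $0,1,2,3$ equals $-6\sum_j(\xi-b_j)^{-4}$ for some $\xi\in(0,3)$. Hence $\sum_jb_j^{-4}$ is bounded. Since $\min_j|b_j|\to\infty$, it follows that $\sum_j|b_j|^{-5}\to0$. Thus the difference between $\psi$ and its cubic Taylor polynomial at $0$ tends to zero locally uniformly in $\mathbb C$. The coefficients of that polynomial are therefore bounded, and along a subsequence $F\to e^V$ with $\deg V\le4$. In case (A) all $b_j$ are positive and $\sum_jb_j^{-3}=-\psi''(0)/2$ is bounded. So $\sum_jb_j^{-4}\to0$ and $\deg V\le3$.

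It remains to determine the degree. The mean $\bar x_*$ increases with $w$, and for $w=0$ it is bounded on $[-T,0]$. So for all $w\ge0$ the mean gap below $x_*$ is at least $3|t|-C$, with $C$ independent of $w$. Thus (\ref{far}) holds for $\Pi^-$ with an $M$ that is independent of $w\ge0$. By (\ref{taylor}) and (\ref{inter}),
\[
V'(w)-wt\le\limsup_{n\to\infty}\bar x_1(t)+C_0,\qquad w\ge0,\quad t\le-M.
\]
Hence $V'(w)/w\to-\infty$ as $w\to+\infty$. In case (P) the same holds as $w\to-\infty$, by symmetry. This proves the lemma.
\end{proof}

\subsection{Proof of proposition \ref{proplimit}}\label{sect4.3}
The Dyson system is determinantal, with a double contour integral kernel, \cite{Jo01}, \cite{KT10}. For $c=0$ the kernel is
\[
-p_{s-t}(x,y)+\sum_jp_{T+s}(a_j,x)\int_\R p_{T+t}(0,v)\prod_{k\ne j}\frac{y+iv-a_k}{a_j-a_k}\,dv.
\]
Include the drift, write the sum as a contour integral, and rescale the integration variables by $T$. After a conjugation the kernel becomes
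\begin{equation}\label{Kn}
-p_{s-t}(x,y)+\frac\vartheta{(2\pi i)^2}\int_\Gamma dw\oint dz\,
\frac{F(w)e^{-t'w^2/2-y'w}}{F(z)e^{-s'z^2/2-x'z}}\frac1{w-z}.
\end{equation}
The $z$-contour surrounds the points $b_j$ without meeting $\Gamma$, and
\[
(s',x')=\frac{(s,x)}{1+s/T},\quad(t',y')=\frac{(t,y)}{1+t/T},\quad
\vartheta=\frac{T\,e^{y^2/2(T+t)-x^2/2(T+s)}}{\sqrt{(T+s)(T+t)}}.
\]
We have $\vartheta\to1$. The estimates below are unaffected if $s,x,t,y$ are replaced by convergent sequences, so we drop the primes.

Let $\Gamma$ be the line $\re w=u$. In case (P) take $u=0$. In case (A) take $u$ so far to the left that $V''(u+1)>\max(s,t)$. Define
\[
q(y)=\frac1{2\pi i}\int_\Gamma F(w)e^{-tw^2/2-yw}\,dw,\qquad
r^\pm(x)=\frac1{2\pi i}\oint\frac{e^{sz^2/2+xz}}{F(z)}\,dz,
\]
where the contour for $r^+$ surrounds the positive $b_j$, and that for $r^-$ the negative ones. In case (A), $r^-=0$. Writing $1/(w-z)$ as the integral of an exponential, we see that the second term in (\ref{Kn}) is $\vartheta$ times
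\begin{equation}\label{split}
-\int_0^\infty r^+(x-\lambda)q(y-\lambda)\,d\lambda+\int_0^\infty r^-(x+\lambda)q(y+\lambda)\,d\lambda.
\end{equation}

Consider first $q$. The function
\[
\log\left|\frac{F(u+iv)}{F(u)}\right|=-\frac{Tv^2}2+\frac12\sum_j\log\Big(1+\frac{v^2}{(u-b_j)^2}\Big)
\]
is concave in $v^2$ and vanishes at $0$. It converges to $-V''(u)v^2/2+V''''(u)v^4/24$. Hence there is an $\epsilon>0$ such that it is at most $-(t+\epsilon)v^2/2$ for all large $|v|$ and $n$. Thus $q$ converges to the same integral with $e^V$ in place of $F$, and
\begin{equation}\label{qb}
|q(y)|\le Ce^{-uy},\qquad y\in\R.
\end{equation}

We turn to $r^+$. Set $S(z)=\log F(z)-sz^2/2$ and
\[
v(a)=\inf\Big\{v>0\,;\,\sum_j|a+iv-b_j|^{-2}\le T-s\Big\},\qquad a\in\R.
\]
By \cite{Bi97}, $a+iv(a)$ is a continuous curve on which $S'$ is real and increases from $-\infty$ to $\infty$. It contains all points of the upper half plane where $S'$ is real. It is piecewise algebraic, passes above the $b_j$, and is real for large $|a|$.

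Let $\Xi$ be large. Choose $z_\Xi$ in the upper half plane with $\re z_\Xi\ge u+1$ and $V'(z_\Xi)-sz_\Xi=\Xi$. As $\Xi\to\infty$ it tends to infinity, in the direction $\pi/3$ in case (P), and along the vertical line $V''(\re z)=s$ in case (A). By Hurwitz's theorem there are points $z_n\to z_\Xi$ with $S'(z_n)=\Xi$, and they lie on the curve. As the upper half of the contour for $r^+$ we take the segment from $u+1$ to $z_n$, together with the part of the curve to the right of $z_n$. The lower half is its mirror image.

Let $x<\Xi$. On this part of the curve $S'-x$ is positive and increasing. Since $d\,\re(xz-S)=-(S'-x)\,da$, the modulus of $e^{xz-S}$ is non-increasing there. An integration by parts gives
\begin{equation}\label{tail}
\left|\int e^{xz-S(z)}\,dz\right|=\left|\int\frac{d\,e^{xz-S(z)}}{S'(z)-x}\right|
\le\frac{2\,|e^{xz_n-S(z_n)}|}{\Xi-x}.
\end{equation}
As $n\to\infty$ the numerator tends to $2|\exp(xz_\Xi+sz_\Xi^2/2-V(z_\Xi))|$, which remains bounded as $\Xi\to\infty$. On the segment we have uniform convergence. Letting first $n$ and then $\Xi$ tend to infinity, and deforming the limiting contour, we find that
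\[
r^+(x)\to\frac1{2\pi i}\int_{\gamma_+}e^{sz^2/2+xz-V(z)}\,dz.
\]
If instead we keep $\Xi$ fixed, we obtain $|r^+(x)|\le Ce^{(u+1)x}$ for $x\le\Xi-1$. In case (P) the function $r^-$ is treated symmetrically. By these bounds and (\ref{qb}), the integrands in (\ref{split}) are $O(e^{-\lambda})$. So (\ref{Kn}) converges to $K_V$, locally uniformly in $x$ and $y$.

The point processes at finitely many times therefore converge in law. In case (A) the same bounds show that the density at a fixed time is at most $Ce^{x'}$ for $x\le0$, so no points escape to $-\infty$. Hence the ordered points converge in the sense of finite-dimensional distributions, and so do their means. The partial sums of the mean curves are convex, and thus converge locally uniformly. Together with (\ref{subg}) this gives tightness, and the proposition is proved.

\section{The Pearcey and tacnode processes}\label{sect5}

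\subsection{Reduction to finite systems}\label{sect5.1}
Let $X$ be as in theorem \ref{thmmain}. Conditionally on $\mathcal T$ it is a Gibbs ensemble with trivial tail, \cite{Dy78}, and the almost sure assumptions continue to hold. We may therefore assume that $\mathcal T$ is trivial.

For positive integers $T$ and $u$, let $Q_{T,u}$ be the conditional law of $X$ given all curves at all times outside $(-T,u)$. By the backward martingale convergence theorem, almost surely, $Q_{T,u}$ converges to a conditional law $Q_T$ as $u\to\infty$, and $Q_T$ converges to the law of $X$ as $T\to\infty$. This holds in the weak sense, and also for the probabilities of any countable family of events.

Fix an outcome for which these statements, theorem \ref{thmstrip} and the assumptions hold. From now on $x(-T)$ and $x(u)$ are non-random configurations. By theorem \ref{thmstrip} we can let $k=k(T,u)$ grow so fast that
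\begin{equation}\label{BTu}
B_{T,u}:=B^{[-k,k]}(x(-T),x(u))\to Q_T
\end{equation}
on $[-T,\infty)$ as $u\to\infty$. In particular this sequence is non-degenerate, and $Q_T$ and $X$ are limits of free systems.

Call two systems {\it $T$-close} if the following holds for their curves with $|j|\le T$, restricted to $[-T,T]$ and with the uniform norm. Their laws are within Prokhorov distance $1/T$, and their mean curves differ by at most $1/T$.

\subsection{Proof of theorem \ref{thmmain}(b)}\label{sect5.2}
All gaps of $x(u)$ are $o(u)$. By (\ref{BTu}) and proposition \ref{propDyson}, there is a Dyson system $D_T$, started at time $-T$, that is $T$-close to $Q_T$. Then $D_T\to X$ in law, and its mean curves are bounded at each time.

Let $K$ be given. Since $X$ opens at $-\infty$, there is a $C$ such that the event
\[
\{x_1(0)\le C,\ x_1(t)\ge(K+1)|t|-C\text{ for all }t\le0\}
\]
has probability greater than $3/4$. The same is then true under $Q_T$ for large $T$. This event must intersect the event in (\ref{cone}) with $\epsilon=1/2$. Hence $\bar x_1(t)\ge K|t|-C'$ on $[-T,0]$ under $Q_T$, with $C'$ independent of $T$. The same argument applies to $\bar x_0$. So the systems $D_T$ satisfy (P), and along a subsequence their kernels converge to $K_V$ with $V$ quartic. Since $D_T\to X$, this is the correlation kernel of $X$.

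\subsection{Conditioning}\label{sect5.3}
For the tacnode we need to know that the conditioning passes to the limit.

\begin{lemma}\label{lemcond}
Let $Y^+_n$ and $Y^-_n$ be independent free systems, with lowest curve $y_1$ and highest curve $y_0$ respectively, on time intervals that increase to $\R$. Assume that they converge in law to an upper and a lower Airy ensemble. Then $m_n=\min(y_1-y_0)$ converges jointly with them to (\ref{m}). Conditioned on $m_n>0$, they converge to the corresponding tacnode ensemble.
\end{lemma}

\begin{proof}
The function $\bar y_1-\bar y_0$ is convex, and it converges to a parabola. It is therefore at least $2|t|-C$ on the whole time interval, for large $n$. By (\ref{cone}), the minimum is attained in a fixed compact interval with probability close to $1$, uniformly in $n$. This gives the first statement. The second follows since $\Prob(m=0)=0$ and $\Prob(m>0)>0$.
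\end{proof}

\begin{proof}[Proof of proposition \ref{propkernel}]
Consider two independent Airy ensembles. By a map (\ref{sym}) we can arrange that both their parabolas have a horizontal tangent at $t=0$. Up to translation and scaling, the ratio of the curvatures and the separation are the only remaining parameters.

The model of \cite{FV12} consists of $n$ bridges from one point back to itself and about $\lambda n$ bridges from a second point back to itself, all conditioned not to collide. In \cite{Jo13}, $\lambda=1$. It is thus a pair of independent free systems conditioned on $m_n>0$. In the scaling of those papers each system converges to an Airy ensemble, \cite{CH14}. The ratio of the curvatures is $\sqrt\lambda$, and the parameter $\sigma$ of the scaling gives an arbitrary separation. By lemma \ref{lemcond} the model converges to the given tacnode ensemble. By the main theorems of \cite{Jo13} and \cite{FV12}, its correlation kernel converges to the extended tacnode kernel.
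\end{proof}

\subsection{Proof of theorem \ref{thmmain}(a)}\label{sect5.4}
Let $B^+_{T,u}$ and $B^-_{T,u}$ be independent systems of bridges with the same endpoints as $B_{T,u}$, indexed by $[1,k]$ and $[-k,0]$. We denote their curves by $y_j$, and those of $B_{T,u}$ by $x_j$. Then $B_{T,u}$ is this pair conditioned on $y_1>y_0$. The main point is to show that this condition is not increasingly unlikely.

The gaps of $B^\pm_{T,u}$ dominate the corresponding gaps of $B_{T,u}$, so the two halves are non-degenerate as $u\to\infty$. Within each half the gaps of $x(u)$ are $o(u)$, and proposition \ref{propDyson} applies. Also, since $X$ opens in both directions, there is an $\epsilon>0$ with $\Prob(\inf_\R g_0>\epsilon)>1/2$. The same then holds under $Q_{T,u}$ for large $T$ and $u$, and the gap $g_0$ of $B_{T,u}$ dominates that of $Q_{T,u}$.

We can therefore choose $u=u(T)\ge T$ so that, omitting $u$ from the notation,
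\begin{itemize}
\item[(1)] $B_T\to X$ in law as $T\to\infty$;
\item[(2)] $B_T^\pm$ are $T$-close to Dyson systems $D_T^\pm$ started at time $-T$;
\item[(3)] $\Prob(\min g_0>\epsilon)\ge1/2$ under $B_T$, for large $T$.
\end{itemize}

By (3) and (\ref{press1}), the pressure $\Pi_0$ of $B_T$ has total mass at most $L=\epsilon^{-1}\log2$. Set $d=\bar x_1-\bar y_1$. It vanishes at both ends of the time interval, and $d\ge0$ by lemma \ref{lemcomp}(a). The pressure in the gap $g_1$ is larger in $B_T$ than in $B_T^+$, by lemmas \ref{lemcomp}(b) and \ref{lemmean}(b). Hence $d''\ge-\Pi_0$. Since $d'\ge0$ at the left end and $d'\le0$ at the right end, it follows that
\begin{equation}\label{lip}
|d'|\le L.
\end{equation}

By (1), $\bar x_1$ converges to the mean of $x_1$ in $X$. This mean grows superlinearly in both directions, by (\ref{open}) and (\ref{cone}). By (\ref{lip}), the convex functions $\bar y_1(t)-\bar y_1(0)$ converge along a subsequence to a function with the same property. By (2) and convexity, the translated systems $D_T^+-\bar y_1(0)$ satisfy (A). So along a further subsequence they converge to an upper Airy ensemble, and by (2) so does $B_T^+-\bar y_1(0)$. In the same way we may assume that $B_T^--\bar y_0(0)$ converges to a lower Airy ensemble.

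It remains to bound the two translations. Set
\[
h_T=\bar y_0(0)-\bar y_1(0),\qquad m_T=\min(y_1-y_0),\qquad\Lambda_T(a)=\log\Prob(m_T>a).
\]
By lemma \ref{lemcond}, $m_T+h_T$ converges in law to a variable $m$ of the form (\ref{m}). By Pr\'ekopa's theorem $\Lambda_T$ is concave, and (3) says that $\Lambda_T(\epsilon)-\Lambda_T(0)\ge-\log2$. Suppose that $h_T\to\infty$ along a subsequence. For fixed $a$ and large $T$, concavity gives
\[
\Lambda_T(a-h_T+\epsilon)-\Lambda_T(a-h_T)\ge-\log2.
\]
In the limit, $\Prob(m>a+\epsilon)\ge\frac12\Prob(m>a)$ for every $a$. This contradicts the cubic decay of $\log\Prob(m>a)$. Hence $h_T$ is bounded from above.

We also have $\bar y_1(0)\le\bar x_1(0)$ and $\bar y_0(0)\ge\bar x_0(0)$, and the right sides are bounded by (1). Thus $\bar y_0(0)$ and $\bar y_1(0)$ are both bounded. Along a subsequence, $B_T^\pm$ themselves converge to an upper and a lower Airy ensemble. By lemma \ref{lemcond}, $B_T$ converges to a tacnode ensemble, which by (1) is $X$. This completes the proof of theorem \ref{thmmain}.

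\section{Auxiliary results}\label{sect6}

It remains to prove the lemmas of section \ref{sect2}.

\begin{proof}[Proof of lemma \ref{lemcomp}]
Let $J=[1,n]$. We discretize time and soften the constraints. Take mesh points $t_0=s,\dots,t_M=u$ with step $\tau$, and variables $z_{j,m}$ with $z_{j,0}=x_j$, $z_{j,M}=y_j$, $z_{0,m}=f(t_m)$ and $z_{n+1,m}=h(t_m)$. Write $g_{j,m}=z_{j+1,m}-z_{j,m}$, and consider the probability density proportional to
\[
\exp\Big(-\sum_{j=1}^n\sum_{m=0}^{M-1}\frac{(z_{j,m+1}-z_{j,m})^2}{2\tau}
-\frac\kappa2\sum_{j=0}^n\sum_{m=1}^{M-1}\max(-g_{j,m},0)^2\Big).
\]
As $\kappa\to\infty$ and then $\tau\to0$ it converges, together with its means, to the conditioned bridges. So it is enough to prove the statements for this density.

The exponent is uniformly concave. Hence the law at time $\sigma$ of the diffusion
\begin{equation}\label{lang}
dz_j=\big(\mathcal Dz_j+\varphi(g_{j-1})-\varphi(g_j)\big)\,d\sigma+\sqrt2\,dW_j
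\end{equation}
converges to this density as $\sigma\to\infty$, together with its means. Here the index $m$ is suppressed, $\mathcal D$ is the second difference in $m$ divided by $\tau$, and $\varphi(g)=\kappa\max(-g,0)$. The function $\varphi$ is non-negative, non-increasing, convex and Lipschitz.

We run (\ref{lang}) for different data with the same noise. We then use the comparison principle for systems of differential equations in which each right side is non-decreasing in all the other variables. The system (\ref{lang}) has this property, also with respect to the data, and this gives (a).

For $1\le j<n$, the drift of $g_j$ is
\[
\mathcal Dg_j+2\varphi(g_j)-\varphi(g_{j-1})-\varphi(g_{j+1}),
\]
which has the same property. The floor and the ceiling enter only through the non-positive terms $-\varphi(g_0)$ and $-\varphi(g_n)$. This gives (b).

If there is no floor, the drift of $S_j=z_1+\dots+z_j$ is $\mathcal DS_j-\varphi(g_j)$. Here $g_j=S_{j+1}-2S_j+S_{j-1}$ for $j<n$, $g_n=h-S_n+S_{n-1}$ and $S_0=0$. This drift is non-decreasing in the other variables, and it is jointly concave in all the variables and data. Hence a convex combination of two solutions is a subsolution for the combined data, and it lies below the solution with those data. This gives (c).
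\end{proof}

\begin{proof}[Proof of lemma \ref{lemmean}]
By continuity we may assume that the endpoints are distinct. On a bounded time interval, a free system then has a log-concave density with respect to independent Brownian bridges or Brownian motions. So its marginals are log-concave by Pr\'ekopa's theorem. The Brascamp--Lieb inequality \cite{BL76} bounds the variance of $x_j(t)-x_j(t')$ by $|t-t'|$. The same bound holds after any exponential tilt by this variable, and integrating twice in $\theta$ gives (\ref{subg}). Dyadic chaining on unit intervals and a union bound give (\ref{cone}).

Let $\phi\ge0$ be smooth, with compact support inside the time interval. Subtracting $\epsilon\phi$ from the $N$ curves $x_i$, $i\le j$, maps the non-colliding paths onto those non-colliding paths for which $g_j>\epsilon\phi$. By the Cameron--Martin formula,
\[
\Prob(g_j>\epsilon\phi)=\E\exp\Big(-\epsilon\sum_{i\le j}\int\phi''x_i\,dt-\frac{N\epsilon^2}2\int(\phi')^2\,dt\Big),\qquad\epsilon\ge0.
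\]
Consequently
\[
\int\phi\,d\Pi_j=-\frac d{d\epsilon}\Big|_{\epsilon=0+}\log\Prob(g_j>\epsilon\phi).
\]
This shows that $\Pi_j$ is positive and has the stated monotonicity. The logarithm is concave in $\epsilon$ by Pr\'ekopa's theorem, which gives (\ref{press1}) for such $\phi$. The general case follows by approximation from below.

A log-concave random variable is at least its mean with probability at least $1/e$, \cite{LV07}. Apply this to $g_j(0)$, and apply (\ref{cone}) with $\epsilon=1/20$ to $x_j$ and $x_{j+1}$. With probability at least $1/e-1/10>1/4$ we then have $g_j(t)>(\bar g_j(t)-C_0-|t|)_+$ for all $t$, provided that $C_0$ is large. Now (\ref{press2}) follows from (\ref{press1}).
\end{proof}

\begin{proof}[Proof of lemma \ref{lemlimit}]
By (\ref{nondeg}) and (\ref{press1}), each $\Pi_j$ has bounded mass on compact subsets of $I$. The mean curves are fixed at $s$. They are also fixed at $u$ in case (i), and in case (ii) we can choose $\ell_n$ so that they are bounded at $s+1$. Since $\bar x_j''=\Pi_j-\Pi_{j-1}$, they are uniformly Lipschitz on compact sets. The centred curves are tight by (\ref{subg}). By (\ref{nondeg}) every limit has positive gaps. The conditional law in the Gibbs property depends continuously on strictly ordered boundary data, so every limit is a Gibbs ensemble.

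For the last statement, consider a Gibbs ensemble on $[s,u]$ and one of its curves, say $x_0$. Let $\phi$ be piecewise linear and vanish at $s$ and $u$. Let $g^\phi$ be the family of gaps obtained when $x_0$ is replaced by $x_0+\phi$, and let $A_\phi$ be the event that they are all positive. The Gibbs property and the Cameron--Martin formula give, for bounded $H$,
\[
\E\big[H(g^\phi)1_{A_\phi}\big]=\E\Big[H(g)1_{A_{-\phi}}\exp\Big(\int\phi'\,dx_0-\frac12\int(\phi')^2\,dt\Big)\Big].
\]
The left side depends only on the law of the gaps. This law therefore determines $\E[\exp\int\phi'\,dx_0\mid g]$ on the event $A_{-\phi}$.

Fix the break points of $\phi$. For almost every $g$, the event $A_{-\phi}$ occurs for all small $\phi$. Let $\xi$ be $x_0$ minus its linear interpolation between $s$ and $u$. Then $\int\phi'\,dx_0$ is an arbitrary linear combination of the values of $\xi$ at the break points. So the conditional Laplace transform of these values is determined near the origin, and the law of the gaps determines the joint law of $(g,\xi)$.

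This settles case (i). In case (ii) it holds for every $u$, and so $\bar x_0$ is determined up to a linear function. By (\ref{subg}), $\tilde x_0(u)/(u-s)\to0$ in probability as $u\to\infty$. Hence $\xi-\E\xi\to\tilde x_0$, and the joint law of $(g,\tilde x_0)$ is determined as well.
\end{proof}

\end{document}
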